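\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\ngen}{\operatorname{ngen}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dtop}{\delta_{\mathrm{top}}}
\newtheorem{fact}{Fact}

\title{The Number of Generators of a Simple $C^*$-Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every value in $\{2,3,\dots,\infty\}$ is shown to be the least number of self-adjoint generators of a simple separable unital $C^*$-algebra. The lower bound comes from norm-microstates and Brouwer's fixed point theorem. It persists when generators are replaced by nuclear subalgebras and the norm by the uniform trace norm.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Voiculescu \cite{V} attached to a self-adjoint tuple in a $C^*$-algebra its norm-microstates, the matrix tuples on which polynomials have nearly the correct norms. Their covering numbers define a dimension $\dtop$. Norm-microstates are not tied to a single trace, so they can fill whole balls of matrices. We use this to count generators.

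Let $\gen(A)$ be the least number of self-adjoint elements generating the unital $C^*$-algebra $A$. Thus $A$ is singly generated when $\gen(A)\le 2$. The generator problem asked whether this holds for every simple separable unital $A$ (\cite[Question 1.2]{TW}, \cite[Problem XCVI]{STW}). It does under various regularity hypotheses \cite{TW,LNR,BCC,ELN2,Ma}, and single generation of all separable II$_1$ factors has been announced \cite{O}. On the other hand, Elliott, Li and Niu \cite{ELN} recently found simple AH algebras which are not singly generated, and Hayes \cite{H} has taken up the problem for $W^*$-bundles. The quantitative problem remains: {\em must a simple separable unital $C^*$-algebra be finitely generated, and which values can $\gen(A)$ take?} To our knowledge this has not been settled before.

Our lower bound applies to a smaller number than $\gen(A)$. Put $\|a\|_{2,u}=\sup_\tau\tau(a^*a)^{1/2}$, the supremum being over the tracial states of $A$. Let $\ngen(A)$ be the least number of {\em nuclear} $C^*$-subalgebras which together generate a $\|\cdot\|_{2,u}$-dense unital subalgebra of $A$. Clearly $\ngen(A)\le\gen(A)$.

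\medskip\noindent
{\bf Theorem A.} {\em For every $0<d\le\infty$ there is a simple separable unital quasidiagonal $C^*$-algebra $A(d)$ such that, for all $p\ge1$,}
\[
1+\frac d{p^2}\ \le\ \ngen(M_p(A(d)))\ \le\ \gen(M_p(A(d)))\ \le\ 2+\frac d{p^2}.
\]

Both numbers therefore equal $1+\lceil d/p^2\rceil$ unless $d/p^2$ is an integer. Taking $n-2<d<n-1$ gives a simple algebra with exactly $n$ generators. No matrix algebra over $A(\infty)$ is generated by finitely many elements, or by finitely many nuclear subalgebras, even in the uniform trace norm.

An $n$-tuple has $\dtop\le n$, so we need a lower bound on $\dtop$ valid for {\em every} generating tuple. Computing it for one tuple is not enough. The semicircular $n$-tuple has $\dtop=n$ \cite{V}, yet Shlyakhtenko \cite{Sh}, building on \cite{O2}, has shown that its $C^*$-algebra does not depend on $n\ge2$. Our algebras have whole balls of norm-microstates. Re-expressing their coordinates through other generators moves such a ball only slightly, and by Brouwer's theorem its dimension cannot drop.

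This plan is modelled on the work of Lindenstrauss and Weiss \cite{LW}. They bound metric mean dimension below by mean dimension, and construct minimal systems in which most coordinates are free. Producing simple limits by inserting finite-dimensional representations goes back to Goodearl \cite{G}, Villadsen \cite{Vi1} and Dadarlat \cite{D}. The passage from norm-microstates to traces is taken from \cite[\S3]{V}. A related invariant is studied in \cite{Mac}.

A nuclear algebra has $\ngen\le1$, so this method says nothing about such algebras. In Section 6, which is independent of the microstates argument, we sharpen the approach of \cite{ELN} and obtain the following complement.

\medskip\noindent
{\bf Theorem B.} {\em Every value in $\{3,4,\dots,\infty\}$ is $\gen(B)$ for some simple separable unital AH algebra $B$.}

\section{Norm-Microstates and Traces}

Throughout, $A$ is a separable unital $C^*$-algebra. On $M_k$ we use the normalized trace $\tr$, its norm $\|\cdot\|_2$ and the operator norm $\|\cdot\|$. The norm of a tuple is the maximum of the norms of its entries. For a set $\Omega$ of matrix tuples, $N_\delta(\Omega)$ is the least number of $\|\cdot\|_2$-balls of radius $\delta$ covering $\Omega$.

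We need three standard estimates, valid for $0<\delta\le1\le R$ with absolute constants $c_0,C_0>0$. The ball $B(k,R)$ of radius $R$ in $(M_k^{sa},\|\cdot\|)$ satisfies
\begin{equation}\label{ball}
(c_0R/\delta)^{k^2}\le N_\delta(B(k,R))\le (C_0R/\delta)^{k^2}
\end{equation}
(see \cite[\S6]{V}). Exponentiating gives
\begin{equation}\label{unit}
N_\delta(U(k))\le (C_0/\delta)^{k^2}.
\end{equation}
Finally,
\begin{equation}\label{low}
N_\delta\{Z\in M_k:\ \|Z\|\le R,\ \rank Z\le\rho k\}\le (C_0R/\delta)^{4\rho k^2}.
\end{equation}
For (\ref{low}), write $Z$ as a $k\times s$ contraction times an $s\times k$ matrix of norm at most $R$, where $s\le\rho k$. Then use that the unit ball of a $D$-dimensional real normed space has an $\varepsilon$-net with at most $(3/\varepsilon)^D$ points.

Let $x=(x_1,\dots,x_n)$ be a self-adjoint tuple in $A$. A {\em test} $\sigma$ consists of a further finite self-adjoint tuple $b$ in $A$, a number $0<\varepsilon\le1$, and finitely many noncommutative polynomials $P$ in $(x,b)$, among them the coordinates. The set of {\em norm-microstates} $\Gamma(x;\sigma,k)$ consists of those $C\in(M_k^{sa})^n$ for which some self-adjoint matrix tuple $C'$ satisfies
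\[
\big|\,\|P(C,C')\|-\|P(x,b)\|\,\big|\le\varepsilon\qquad\text{for all $P$ in $\sigma$}.
\]
Following \cite[\S6]{V}, put
\[
D_\delta(x)=\inf_\sigma\ \limsup_{k\to\infty}\ k^{-2}\log N_\delta(\Gamma(x;\sigma,k)),\qquad
\dtop(x:A)=\limsup_{\delta\to0}\frac{D_\delta(x)}{|\log\delta|}.
\]
When $x$ generates $A$, the tuple $b$ can be approximated by polynomials in $x$ and omitted, and we write $\dtop(x)$.

Finitely many tests can be merged into one. Hence $D_\delta(x,x')\le D_\delta(x)+D_\delta(x')$, and
\begin{equation}\label{sub}
\dtop(x,x':A)\le\dtop(x:A)+\dtop(x':A).
\end{equation}

The {\em law} of $x$ under a tracial state $\tau$ is the functional $P\mapsto\tau(P(x))$. Laws carry the topology of pointwise convergence, and the laws of $x$ under all tracial states of $A$ form a compact set $\mathcal L(x)$. The next observation is from \cite[\S3]{V}.

\begin{fact}\label{traces}
For every open set $\mathcal O\supset\mathcal L(x)$ there is a test $\sigma$ such that, for all $k$, every element of $\Gamma(x;\sigma,k)$ has its law in $\mathcal O$.
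\end{fact}

To see this, let $b$ be a dense sequence in $A^{sa}$. Take increasing tests $\sigma_l$ which exhaust $b$ and the polynomials with coefficients in $\mathbb Q[i]$, with tolerances tending to $0$. Suppose each $\sigma_l$ admits a microstate $(C_l,C_l')$ for which the law of $C_l$ is outside $\mathcal O$. Along a subsequence, $\tr P(C_l,C_l')$ converges for all these polynomials. The limit is positive, tracial and bounded by $\|P(x,b)\|$, so it defines a tracial state of $A$. The laws of the $C_l$ then converge to a point of $\mathcal L(x)$, a contradiction.

\section{Nuclear Subalgebras}

The following is a version, in the presence of $A$, of a result of Hadwin, Li and Shen \cite{HLS}.

\begin{fact}\label{nuc}
If $x$ lies in a nuclear $C^*$-subalgebra of $A$, then $\dtop(x:A)\le1$. Consequently, if the entries of $x$ are drawn from $n$ nuclear subalgebras, then $\dtop(x:A)\le n$.
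\end{fact}

We use a theorem of Jung \cite{J1,J2}. Suppose a self-adjoint tuple generates a hyperfinite tracial von Neumann algebra, and let $R,\delta>0$. Then its law has a neighbourhood such that, for all large $k$, any two tuples in $M_k^{sa}$ of norm at most $R$ with laws in that neighbourhood are within $\delta$ in $\|\cdot\|_2$ after a unitary conjugation.

Let $R=\|x\|+1$. Under each tracial state of $A$, the tuple $x$ generates a subalgebra of a finite injective von Neumann algebra. This subalgebra is hyperfinite by \cite{Co}. Cover $\mathcal L(x)$ by finitely many of Jung's neighbourhoods, say $J$ of them, and apply Fact \ref{traces} to their union. For the resulting test and all large $k$, the microstates lie within $\delta$ of $J$ unitary orbits of tuples of norm at most $R$. Conjugation is $2R$-Lipschitz in the unitary, so (\ref{unit}) gives
\[
N_{2\delta}(\Gamma(x;\sigma,k))\le J\,(2RC_0/\delta)^{k^2}.
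\]
Since $J$ does not depend on $k$, we get $\dtop(x:A)\le1$. The second assertion follows from (\ref{sub}).

\section{The Inequality $1+m\theta^2\le\ngen$}

Let $m\in\mathbb N$ and $\theta>0$. We say that $A$ has {\em $m$ free coordinates of density $\theta$} if there are
\begin{itemize}
\item unital $C^*$-subalgebras $A_0\subset A_1\subset\cdots$ with dense union, and unital subalgebras $F_0\subset F_1\subset\cdots$ with $M_{k_i}\cong F_i\subset A_i$ and $k_i\to\infty$;
\item self-adjoint contractions $T_1,\dots,T_m\in A_0$, and projections $r_i\in F_i$ with $\tr r_i\ge\theta$;
\item for each $i$ and each $m$-tuple $Y$ of self-adjoint contractions in $r_iF_ir_i$, a $*$-homomorphism $\pi_Y:A_i\to F_i$ which is the identity on $F_i$ and satisfies $r_i\pi_Y(T_j)r_i=Y_j$.
\end{itemize}
We also require $Y\mapsto\pi_Y(a)$ to be continuous for each $a\in A_i$.

\begin{fact}\label{lower}
Let $A$ be simple, with $m$ free coordinates of density $\theta$. For every $\gamma>0$ there are a finite set $S\subset A$ and $\eta>0$ with the following property. If $x$ is a self-adjoint tuple such that each element of $S$ is at $\|\cdot\|_{2,u}$-distance less than $\eta$ from a polynomial in $x$, then
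\[
\dtop(x:A)\ge1+m\theta^2-\gamma.
\]
In particular $\ngen(A)\ge1+m\theta^2$.
\end{fact}

The last assertion follows from the first and Fact \ref{nuc}: draw $x$ from the given nuclear subalgebras, and let $\gamma\to0$. In the first assertion, $m\theta^2$ will come from varying $Y$, and the term $1$ from unitary conjugation.

Choose $i_0$ so that $K=k_{i_0}$ satisfies $K^{-2}<\gamma/2$, and let $(e_{ab})$ be matrix units of $F_{i_0}$. Let $S$ consist of the $e_{ab}$ and the $T_j$. Choose $\eta$ so small that
\[
\rho=2^{12}K^2\eta^2\qquad\text{satisfies}\qquad 4\rho(m+1)<\gamma/2.
\]
Given $x$ as in the statement, fix polynomials with
\[
\|Q_{ab}(x)-e_{ab}\|_{2,u}<\eta,\qquad \|Q_j(x)-T_j\|_{2,u}<\eta .
\]

\subsection*{A Ball of Microstates}

Let $i\ge i_0$, write $k=k_i$ and $r=r_i$, and identify $F_i$ with $M_k$. The map
\[
E(Z)=K^{-1}\sum_{a,b}e_{ab}Ze_{ba}
\]
is the trace-preserving conditional expectation of $M_k$ onto the commutant of $F_{i_0}$, a copy of $M_{k/K}$. Put
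\[
V=\{H\in M_k^{sa}:E(H)=0\}\times(rM_k^{sa}r)^m,
\]
and let $\mathcal B$ be the unit ball of $V$ for the operator norm. The map
\[
\Pi(Z_0,Z_1,\dots,Z_m)=(Z_0-E(Z_0),\,rZ_1r,\dots,rZ_mr)
\]
projects $(M_k^{sa})^{m+1}$ onto $V$. Its norm is at most $2$ for $\|\cdot\|$ and at most $1$ for $\|\cdot\|_2$.

Set $t=1/8$. For $v=(H,Y)\in\mathcal B$ define a unital $*$-homomorphism
\[
\varphi_v:A_i\to M_k,\qquad \varphi_v(a)=e^{itH}\pi_Y(a)e^{-itH}.
\]
Choose self-adjoint tuples $x^{(i)}$ in $A_i$ converging to $x$ in norm, and put $C_v=\varphi_v(x^{(i)})$. This depends continuously on $v$.

We claim that {\em for every test $\sigma$, for all large $i$ and all $v\in\mathcal B$,}
\begin{equation}\label{micro}
\begin{gathered}
C_v\in\Gamma(x;\sigma,k),\\
\|Q_{ab}(C_v)-\varphi_v(e_{ab})\|_2<\eta,\qquad \|Q_j(C_v)-\varphi_v(T_j)\|_2<\eta .
\end{gathered}
\end{equation}
Indeed, take any sequence $v_i$, one from each stage, and any free ultrafilter $\omega$. On $\bigcup A_i$, the formula $a\mapsto\lim_\omega\|\varphi_{v_i}(a)\|$ defines a nonzero $C^*$-seminorm dominated by the norm. It extends to $A$, and it equals the norm because $A$ is simple. Likewise $a\mapsto\lim_\omega\tr\varphi_{v_i}(a)$ extends to a tracial state of $A$. Approximate the auxiliary tuple of $\sigma$ from the $A_i$, as we did for $x$. Then (\ref{micro}) holds for $v_i$ along $\omega$. Since the sequence and the ultrafilter were arbitrary, the claim follows.

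\subsection*{Recovering the Parameter}

For matrices $z=(z_{ab})$ and $w=(w_j)$, define the real-linear map
\[
\Lambda(z,w)=\Big(t^{-1}\operatorname{Im}\Big(K^{-1}\sum_{a,b}z_{ab}e_{ba}\Big),\ \operatorname{Re}w_1,\dots,\operatorname{Re}w_m\Big),
\]
and put $\Lambda_v=\Lambda\big((\varphi_v(e_{ab})),(\varphi_v(T_j))\big)$.

Write $u=e^{itH}=1+itH+W$, where $\|W\|\le t^2/2$. Since $E(H)=0$,
\[
K^{-1}\sum_{a,b}ue_{ab}u^*e_{ba}=uE(u^*)=1+itH+W+uE(W^*).
\]
So the first entry of $\Lambda_v$ is within $t$ of $H$ in operator norm. The other entries are within $2t$ of the $\pi_Y(T_j)$. Therefore
\begin{equation}\label{decode}
\|\Pi\Lambda_v-v\|\le2t=\tfrac14 .
\end{equation}

Now replace the elements of $S$ by their polynomial approximations. Put
\[
G(C)=\Lambda\big((Q_{ab}(C)),(Q_j(C))\big),\qquad Z(v)=G(C_v)-\Lambda_v .
\]
There is $L\ge1$, independent of $i$ and $\sigma$, such that $G$ is $L$-Lipschitz for $\|\cdot\|_2$ on tuples of norm at most $\|x\|+1$, and such that $\|Z(v)\|\le L$ whenever (\ref{micro}) holds. By (\ref{micro}) we also have $\|Z(v)\|_2\le8K\eta$.

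The error $Z(v)$ need not be small in operator norm, so we split it. Let $\chi$ be the nearest point map of $\mathbb R$ onto $[-\frac18,\frac18]$. Apply it to each of the $m+1$ self-adjoint matrices in $Z(v)$, and put
\[
Z'(v)=\chi(Z(v)),\qquad Z''(v)=Z(v)-Z'(v).
\]
By Chebyshev's inequality, each matrix in $Z''(v)$ has rank at most $64(8K\eta)^2k=\rho k$. Thus $Z''(v)$ belongs to the set $\mathcal R$ of self-adjoint $(m+1)$-tuples of norm at most $L$ whose entries have rank at most $\rho k$.

The map
\[
\Phi:\mathcal B\to V,\qquad \Phi(v)=\Pi\big(G(C_v)-Z''(v)\big)=\Pi\Lambda_v+\Pi Z'(v),
\]
is continuous, and $\|\Phi(v)-v\|\le\frac12$ by (\ref{decode}). For $w\in\frac12\mathcal B$, the map $v\mapsto w+v-\Phi(v)$ sends the compact convex set $\mathcal B$ into itself. By Brouwer's theorem it has a fixed point, and at that point $\Phi(v)=w$. We conclude that, for all large $i$,
\begin{equation}\label{onto}
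\tfrac12\mathcal B\ \subset\ \Pi\big(G(\Gamma(x;\sigma,k))-\mathcal R\big).
\end{equation}

\subsection*{Counting}

Below, $c$ denotes positive constants independent of $i$, $\sigma$ and $\delta$, and $\delta$ is smaller than some such constant. From (\ref{onto}) and (\ref{low}),
\begin{equation}\label{count}
N_{(2L+1)\delta}(\tfrac12\mathcal B)\le N_\delta(\Gamma(x;\sigma,k))\,(C_0L/\delta)^{4\rho(m+1)k^2}.
\end{equation}

The set $\frac12\mathcal B$ is a product of $m+1$ balls. Each of the last $m$ is a ball in a matrix algebra of size at least $\theta k$, so by (\ref{ball}) its covering number is at least $(c/\delta)^{\theta^2k^2}$. For the first, note that $B(k,\frac14)$ lies in the sum of that ball and the ball of radius $\frac14$ in the range of $E$. Applying (\ref{ball}) in sizes $k$ and $k/K$, its covering number is at least $c^{k^2}\delta^{-(1-K^{-2})k^2}$. Products of separated sets are separated, so
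\[
N_\delta(\tfrac12\mathcal B)\ge c^{k^2}\,\delta^{-(1-K^{-2}+m\theta^2)k^2}.
\]
Insert this in (\ref{count}), let $i\to\infty$, and take the infimum over $\sigma$. We obtain
\[
D_\delta(x)\ge\big(1+m\theta^2-K^{-2}-4\rho(m+1)\big)|\log\delta|+\log c .
\]
Dividing by $|\log\delta|$ and letting $\delta\to0$ proves Fact \ref{lower}.

\section{The Algebras $A(d)$}

Given $0<d\le\infty$, choose $m\in\mathbb N\cup\{\infty\}$ and $0<\theta<1$ with $m\theta^2=d$. Choose rational numbers $1=\theta_0>\theta_1>\cdots$ converging to $\theta$. The index $j$ runs from $1$ to $m$, or through $\mathbb N$ if $m=\infty$.

For a projection $r\in M_k$, let $\mathcal P(k,r)$ be the universal unital $C^*$-algebra generated by a unital copy of $M_k$ and self-adjoint contractions $Y_j=rY_jr$. A representation on $\mathbb C^k\otimes\mathcal H$, standard on $M_k$, is simply a choice of self-adjoint contractions on $r\mathbb C^k\otimes\mathcal H$.

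{\em The algebra $\mathcal P(k,r)$ is residually finite-dimensional}, by Choi's argument \cite{Ch}. Take a faithful representation and compress the $Y_j$ to $\mathbb C^k\otimes\mathcal H_l$, where the $\mathcal H_l$ are finite-dimensional and increase to $\mathcal H$. This gives finite-dimensional representations which converge strongly on the generators, and which therefore recover the norm.

We construct inductively algebras $A_i=\mathcal P(k_i,r_i)$ with $\tr r_i=\theta_i$ and generators $Y_{i,j}$. We also construct self-adjoint contractions $D_{i,j}\in(1-r_i)M_{k_i}(1-r_i)$ and unital embeddings $A_i\subset A_{i+1}$, in such a way that
\[
T_j=D_{i,j}+Y_{i,j}
\]
does not depend on $i$. Begin with $k_0=1$, $r_0=1$ and $D_{0,j}=0$. Thus $A_0$ is generated by the universal tuple of self-adjoint contractions, as in \cite[\S5]{V}. Each time an algebra $A_i$ has been constructed, fix a dense sequence in it.

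Given $A_i$, choose a unital finite-dimensional representation $\psi_i$, standard on $M_{k_i}$, such that $\|\psi_i(a)\|\ge\|a\|/2$ for the first $i$ terms of each of the sequences in $A_0,\dots,A_i$. Choose $l$ and a projection $f\in M_l$ such that $\tr f=\theta_{i+1}/\theta_i$ and the rank of $1-f$ is divisible by $\dim\psi_i/k_i$. After passing to a multiple, we may regard $\psi_i$ as a $*$-homomorphism
\[
\psi_i:A_i\to M_{k_i}\otimes(1-f)M_l(1-f)
\]
with $\psi_i(a)=a\otimes(1-f)$ for $a\in M_{k_i}$. Put
\[
k_{i+1}=k_il,\qquad r_{i+1}=r_i\otimes f,\qquad D_{i+1,j}=D_{i,j}\otimes f+\psi_i(T_j).
\]
Define $\iota:A_i\to A_{i+1}$ by
\[
\iota(a)=a\otimes1\quad(a\in M_{k_i}),\qquad \iota(Y_{i,j})=Y_{i+1,j}+\psi_i(Y_{i,j}).
\]
The last two summands have orthogonal supports under $r_i\otimes1$, so $\iota$ is well defined. It sends $D_{i,j}+Y_{i,j}$ to $D_{i+1,j}+Y_{i+1,j}$. Moreover $1\otimes f$ commutes with the range of $\iota$, and
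\begin{equation}\label{eval}
(1\otimes(1-f))\,\iota(a)=\psi_i(a)\qquad(a\in A_i).
\end{equation}

The map $\iota$ is injective. Indeed, given a representation of $A_i$ by operators $y_j$ on $\mathbb C^{k_i}\otimes\mathcal H$, represent $A_{i+1}$ on $\mathbb C^{k_i}\otimes\mathcal H\otimes\mathbb C^l$ by the operators $y_j\otimes f$. Composing with $\iota$ and cutting down by $f$ gives a multiple of the original representation.

Let $A(d)$ be the inductive limit. It is generated by the $T_j$ and the UHF algebra $U=\overline{\bigcup M_{k_i}}$.

\begin{fact}\label{model}
The algebra $A(d)$ is simple and quasidiagonal. For every $p\ge1$ and every finite $m'\le m$, the algebra $M_p(A(d))$ has $m'$ free coordinates of density $\theta/p$.
\end{fact}

A nonzero closed ideal contains a nonzero element $a$ of some $A_s$. Choose a term $a'$ of the dense sequence in $A_s$ with $\|a-a'\|<\|a\|/4$. For large $i$,
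\[
\|\psi_i(a)\|\ge\|a'\|/2-\|a\|/4>0 .
\]
By (\ref{eval}) the ideal contains a nonzero element of $M_{k_{i+1}}$, and hence contains $1$. So $A(d)$ is simple. It is quasidiagonal because it is the closure of an increasing union of residually finite-dimensional subalgebras.

For the second assertion with $p=1$, take $F_i=M_{k_i}$. Let $\pi_Y$ send $Y_{i,j}$ to $Y_j$ for $j\le m'$, and to $0$ for the remaining $j$. For general $p$, use $M_p\otimes A_i$, $M_p\otimes F_i$, $e_{11}\otimes T_j$, $e_{11}\otimes r_i$ and $\mathrm{id}\otimes\pi_Y$.

\section{Counting Generators}

Facts \ref{lower} and \ref{model} give
\[
\ngen(M_p(A(d)))\ge1+d/p^2,
\]
including the case $d=\infty$. For the upper bound let $d<\infty$.

We use the classical device of storing generators in matrix entries (compare \cite{OZ}): {\em if $C$ is unital, $n\ge2$ and $\gen(C)\le(n-1)k^2-2(k-1)$, then $\gen(M_k(C))\le n$.} Take $x_1=\operatorname{diag}(1,\dots,k)$, which generates the diagonal matrix units. The self-adjoint matrices $x_2,\dots,x_n$ have room for $(n-1)k^2$ self-adjoint elements of $C$, namely the diagonal entries and the real and imaginary parts of the entries above the diagonal. Set the superdiagonal entries of $x_2$ equal to $1$. This uses $2(k-1)$ places and yields all the matrix units. The remaining places hold the generators of $C$.

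Write $A(d)=M_{k_i}(C_i)$, where $C_i$ is the relative commutant of $M_{k_i}$. The algebra $C_i$ is generated by the entries of the $Y_{i,j}$ and by the relative commutant of $M_{k_i}$ in $U$. The entries amount to $m\theta_i^2k_i^2$ self-adjoint elements. The relative commutant is UHF, hence generated by two self-adjoint elements \cite{To}. Thus
\[
\gen(C_i)\le m\theta_i^2k_i^2+2 .
\]

Let $n=\lfloor d/p^2\rfloor+2$, so that $(n-1)p^2>d=\lim_i m\theta_i^2$. For large $i$,
\[
m\theta_i^2k_i^2+2\le(n-1)(pk_i)^2-2(pk_i-1).
\]
Hence $M_p(A(d))=M_{pk_i}(C_i)$ is generated by $n$ self-adjoint elements. {\em This completes the proof of Theorem A.}

We shall also need a remark about corners. Let $q$ be a full projection in a unital algebra $C$. There are $v_1=q$ and $v_2,\dots,v_M\in qC(1-q)$ with $\sum v_a^*v_a=1$. The map $z\mapsto(v_azv_b^*)_{a,b}$ is a $*$-homomorphism from $C$ to $M_M(qCq)$, and its $(1,1)$ entry is $qzq$. So $qCq$ is generated by the entries of the images of $1$ and of the generators of $C$. This gives
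\begin{equation}\label{corner}
\gen(qCq)\le M^2(\gen(C)+1).
\end{equation}

\section{The Nuclear Case}

Here we prove Theorem B. The algebras are of Villadsen's second type \cite{Vi2}, and the idea of using them to obstruct generation is due to Elliott, Li and Niu \cite{ELN}. To get exact values we compute an Euler class on a projectivized bundle.

\begin{fact}\label{euler}
Let $n\ge2$, and let $\mu_1,\dots,\mu_s\ge2$ and $N_j\ge(n-1)\mu_j$ be integers. Over $\prod_j\mathbb{CP}^{N_j}$ consider $F=\mathbb C\oplus\bigoplus_j\zeta_j^{\oplus\mu_j}$, where $\zeta_j$ is the hyperplane bundle of the $j$-th factor. Then any $n$ continuous sections of $\End F$ have a common eigenvector in some fibre.
\end{fact}

By restriction we may assume $N_j=(n-1)\mu_j$, so that $N_j\ge n$. Let $\lambda$ be the tautological line bundle over the projectivization $\mathbb P(F)$. A section of $\End F$ induces a section of $\lambda^*\otimes(F/\lambda)$, and this vanishes exactly at its eigenlines. So it suffices to show that the $n$-th power of the Euler class of this bundle is nonzero.

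Put $h=c_1(\lambda^*)$, $z_j=c_1(\zeta_j)$ and
\[
g(h)=h\prod_j(h+z_j)^{\mu_j}.
\]
The Euler class in question is $c_{\rank F-1}(\lambda^*\otimes F)=g'(h)$. Integration over the fibre sends a polynomial in $h$ to the coefficient of $h^{-1}$ in its quotient by $g$, expanded at infinity. We have
\[
\frac{(g')^n}{g}=h^{n-1}\prod_j(h+z_j)^{N_j}\Big(\frac1h+\sum_j\frac{\mu_j}{h+z_j}\Big)^n .
\]
Expand the last power. A term which contains $(h+z_j)^{-1}$ at least once contains it at most $N_j$ times, so it is a polynomial in $z_j$ of degree less than $N_j$. Hence the top class $\prod z_j^{N_j}$ occurs only in the term $h^{-1}\prod(h+z_j)^{N_j}$, where its coefficient is $h^{-1}$. The Euler number is therefore $1$, which proves Fact \ref{euler}.

\medskip
Let $2\le n_1\le n_2\le\cdots$ be integers. Start with a point $X_0$ and the line $E_0=\mathbb C$. Given a bundle $E_{i-1}$ over $X_{i-1}$, choose $s_i\ge2$ points $y_1,\dots,y_{s_i}$ of $X_{i-1}$ which are $1/i$-dense for the maximum metric on this product. Put
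\[
m_i=s_i\rank E_{i-1},\qquad X_i=X_{i-1}\times\mathbb{CP}^{(n_i-1)m_i},\qquad E_i=E_{i-1}\oplus\zeta_i^{\oplus m_i},
\]
with pull-backs understood. Let $B_i$ be the algebra of continuous sections of $\End E_i$. Embed $B_{i-1}$ in $B_i$ by
\[
a\mapsto a\oplus\bigoplus_{t\le s_i}a(y_t)\otimes1_{\zeta_i}.
\]
By density of the points, a nonzero element of any $B_j$ has a nowhere vanishing, hence full, image at some later stage. So the limit $B$ is a simple unital AH algebra.

Let $q_j\in B_j$ be the projection onto the summand $\mathbb C$. We claim that
\begin{equation}\label{ahlower}
\gen(q_jBq_j)>n_{j+1}.
\end{equation}
For $i>j$, the range of $q_j$ in $E_i$ is $\mathbb C\oplus\bigoplus_{j<l\le i}\zeta_l^{\oplus\mu_l}$ with $2\le\mu_l\le m_l$. So Fact \ref{euler} applies to $q_jB_iq_j$ with $n=n_{j+1}$. Suppose self-adjoint elements $x_1,\dots,x_n$ generate $q_jBq_j$, and approximate them by self-adjoint elements of $q_jB_iq_j$. A common eigenvector of the approximants defines a state, which we extend to $q_jBq_j$. A weak$^*$ limit point $\phi$ of these states satisfies $\phi(x_a^2)=\phi(x_a)^2$ for all $a$, so it is a character. This is impossible, because $q_jBq_j$ is simple and infinite-dimensional. This proves (\ref{ahlower}).

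First take $n_i=n$ for all $i$. Since $q_0=1$, we have $\gen(B)>n$. For the reverse bound we use a consequence of Thiel's computation of the generator rank \cite{Th}. If $E$ is a bundle of rank $k\ge2$ over a compact manifold $X$ with $\dim X<2n(k-1)$, then the generating tuples are dense among the self-adjoint $(n+1)$-tuples of sections of $\End E$. This applies to $B_i$ for $i\ge1$, because
\[
\dim X_i=2(n-1)(\rank E_i-1).
\]
So for each $b\in B$ and $\varepsilon>0$, the self-adjoint $(n+1)$-tuples in $B$ whose generated algebra comes within distance less than $\varepsilon$ of $b$ form a dense open set. By Baire's theorem, {\em $\gen(B)=n+1$.}

Next, $q_j$ is already full in $B_j$. So the number $M=M_j$ in (\ref{corner}) for the corner $q_jBq_j$ is known before $n_{j+1}$ has to be chosen. Choose $n_{j+1}\ge(j+1)M_j^2$. Then (\ref{corner}) and (\ref{ahlower}) give $\gen(B)>j$ for every $j$, so {\em $\gen(B)=\infty$.} This proves Theorem B.

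\section{Concluding Remarks}

\subsection{The Least Value of $\dtop$}

Although $\dtop(x)$ depends on the generating tuple $x$, its infimum over such tuples is an isomorphism invariant, and it is nontrivial on simple algebras. {\em For $d<\infty$, this infimum equals $1+d$ for $A(d)$.}

The lower bound is Fact \ref{lower}. For the upper bound, let $x'$ consist of two self-adjoint generators of $U$ together with $r_i$ and the $D_{i,j}$. Then $x=(x',T_1,\dots,T_m)$ generates $A(d)$. By the proof of Fact \ref{nuc}, the microstates of $x'$ for a fine test fall into at most $J(C/\delta)^{k^2}$ sets of diameter $\delta$, with $C$ independent of $\delta$ and $k$. On each set, the matrices representing $r_i$ are within $O(\delta)$ of a single projection, whose trace is at most $\theta_i+\delta$ by Fact \ref{traces}. Since $T_j=D_{i,j}+r_iT_jr_i$, the microstates of the $T_j$ then require at most $(C/\delta)^{m(\theta_i+\delta)^2k^2}$ balls of radius $O(\delta)$. Hence $\dtop(x)\le1+m\theta_i^2$, which tends to $1+d$.

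\subsection{Morita Equivalence}

A unital algebra Morita equivalent to $A(\infty)$ has a matrix algebra containing $A(\infty)$ as a full corner. By (\ref{corner}), no such algebra is finitely generated.

\subsection{Two Questions}

When $d$ is an integer, Theorem A leaves the two possibilities $d+1$ and $d+2$ for $\gen(A(d))$. We do not know which occurs.

For $d>1$ the algebra $A(d)$ contains a universal pair of self-adjoint contractions, so it is not exact. Can a simple {\em exact} $C^*$-algebra require more than two nuclear subalgebras to generate it in the uniform trace norm?

\begin{thebibliography}{99}

\bibitem{BCC} B. Bouwen, J. Castillejos and J. Curda, The generator problem for $C^*$-algebras with comparison, arXiv:2610.13792.

\bibitem{Ch} M.-D. Choi, The full $C^*$-algebra of the free group on two generators, Pacific J. Math. 87 (1980), 41--48.

\bibitem{Co} A. Connes, Classification of injective factors, Ann. of Math. 104 (1976), 73--115.

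\bibitem{D} M. Dadarlat, Nonnuclear subalgebras of AF algebras, Amer. J. Math. 122 (2000), 581--597.

\bibitem{ELN} G. A. Elliott, C. G. Li and Z. Niu, A simple separable $C^*$-algebra which is not singly generated, arXiv:2608.13707.

\bibitem{ELN2} G. A. Elliott, C. G. Li and Z. Niu, On the generators of separable unital $C^*$-algebras, arXiv:2610.17411.

\bibitem{G} K. R. Goodearl, Notes on a class of simple $C^*$-algebras with real rank zero, Publ. Mat. 36 (1992), 637--654.

\bibitem{HLS} D. Hadwin, Q. Li and J. Shen, Topological free entropy dimensions in nuclear $C^*$-algebras and in full free products of unital $C^*$-algebras, Canad. J. Math. 63 (2011), 551--590.

\bibitem{H} B. Hayes, On generators for $W^*$-bundles, arXiv:2609.16428.

\bibitem{J1} K. Jung, The free entropy dimension of hyperfinite von Neumann algebras, Trans. Amer. Math. Soc. 355 (2003), 5053--5089.

\bibitem{J2} K. Jung, Amenability, tubularity, and embeddings into $\mathcal R^\omega$, Math. Ann. 338 (2007), 241--248.

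\bibitem{LNR} C. G. Li, Z. Niu and V. M. Ruzicka, Villadsen algebras are singly generated, arXiv:2604.07688.

\bibitem{LW} E. Lindenstrauss and B. Weiss, Mean topological dimension, Israel J. Math. 115 (2000), 1--24.

\bibitem{Ma} X. Ma, A single generation theorem for simple unital $C^*$-algebras with CPoU and comparison, arXiv:2610.28478.

\bibitem{Mac} C. MacMahon, 1-bounded entropy for $C^*$-algebras, arXiv:2608.15409.

\bibitem{OZ} C. L. Olsen and W. R. Zame, Some $C^*$-algebras with a single generator, Trans. Amer. Math. Soc. 215 (1976), 205--217.

\bibitem{O} OpenAI, Relative generation and the generator problem for finite factors, preprint, 2026, github.com/openai/math.

\bibitem{O2} OpenAI, An isomorphism of the free group factors, preprint, 2026, github.com/openai/math.

\bibitem{STW} C. Schafhauser, A. Tikuisis and S. White, Nuclear $C^*$-algebras: 99 problems, arXiv:2506.10902.

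\bibitem{Sh} D. Shlyakhtenko, On the isomorphism of semicircular algebras: free complementation in free group factors, arXiv:2610.19590.

\bibitem{Th} H. Thiel, The generator rank of subhomogeneous $C^*$-algebras, Canad. J. Math. 75 (2023).

\bibitem{TW} H. Thiel and W. Winter, The generator problem for $\mathcal Z$-stable $C^*$-algebras, Trans. Amer. Math. Soc. 366 (2014), 2327--2343.

\bibitem{To} D. M. Topping, UHF algebras are singly generated, Math. Scand. 22 (1968), 224--226.

\bibitem{Vi1} J. Villadsen, Simple $C^*$-algebras with perforation, J. Funct. Anal. 154 (1998), 110--116.

\bibitem{Vi2} J. Villadsen, On the stable rank of simple $C^*$-algebras, J. Amer. Math. Soc. 12 (1999), 1091--1102.

\bibitem{V} D. Voiculescu, The topological version of free entropy, Lett. Math. Phys. 62 (2002), 71--82.

\end{thebibliography}

\end{document}
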